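\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\newcommand{\cf}{{\it cf. }}
\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\inv}{\operatorname{inv}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{Th}{Theorem}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
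\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Weak approximation for conic bundles]{Weak approximation for conic bundles defined over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Weak approximation, conic bundles, rational curves, finite fields, additive polynomials.}
\subjclass[2020]{14G12, 14G15, 14M22, 11T06}

\begin{abstract}
We study rational curves with prescribed values on varieties over a finite field $k$. The main result is that a conic bundle over $\P^n_k$ satisfies weak approximation over $k(t)$ away from any two places of degree one, and that the value of the curve may still be prescribed at these two places. In particular, the interpolation theorem of Koll\'ar and Szab\'o holds for conic bundles over every finite field. This follows from a fibration theorem which makes no hypothesis on the degenerate fibres, and in which Schinzel's hypothesis is replaced by a construction with additive polynomials.
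\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective variety over a finite field $k=\F_q$. Given a finite subscheme $D$ of a curve $C$ and a morphism $D\to X$, one may ask for an extension $C\to X$. This is the problem of weak approximation for $X$ over $k(C)$, and it is expected to have a solution whenever $X$ is separably rationally connected \cite{ksz,kollar}. Koll\'ar and Szab\'o found rational curves through prescribed closed points when $q$ is large in terms of both $X$ and the points \cite{ksz}. We show here that, for conic bundles, \emph{the size of $k$ plays no role}.

\begin{Th}[\cf Cor. \protect{\ref{c.towers}} and Th. \protect{\ref{t.curves}}]\label{T1}
Let $X$ be a smooth projective variety over a finite field $k$, with a morphism to $\P^n$ whose generic fibre is a smooth conic. Put $K=k(t)$. Then:\\
a) $X(K)$ is dense in $\prod_{v\ne 0,\infty}X(K_v)$.\\
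b) If $D\subset\P^1$ is a finite subscheme which is reduced at $0$ and $\infty$, every morphism $D\to X$ extends to a morphism $\P^1\to X$.\\
c) Suppose that $n=1$ and that the singular geometric fibres are pairs of lines. If $D$ is a finite reduced subscheme of any smooth projective curve $C$, every morphism $D\to X$ extends to a morphism $C\to X$.
\end{Th}

For instance, every map of sets $\P^1(k)\to X(k)$ comes from a rational curve. Koll\'ar proved this last property for smooth cubic hypersurfaces when $q\ge 8$ \cite{kollar}. See Hu \cite{hu} for further results over large finite fields, and Tian--Zhang \cite{tz} for cubic hypersurfaces and quartic del Pezzo surfaces.

For conic bundle surfaces with many degenerate fibres, such statements were available only conditionally: Boughattas \cite[\S 5]{bou} deduces them from the function field analogue of the conjecture of Colliot-Th\'el\`ene and Sansuc on the Brauer--Manin obstruction. The unconditional results concern the existence of rational curves, under restrictions on the degenerate fibres. In odd characteristic, Koll\'ar and Mella allow at most seven of them \cite{km}, Mestre requires $q$ to be exponentially large in their number \cite{mestre}, and Boughattas requires that they lie over rational points, with at most two exceptions \cite{bou}.

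Theorem \ref{T1} settles the interpolation problem for reduced subschemes. It falls short of the full conjecture of Colliot-Th\'el\`ene and Sansuc for these varieties: we cannot prescribe higher jets at the two places $0$ and $\infty$. These may of course be replaced by any two places of degree one.

Parts a) and b) are cases of a general fibration theorem. Say that a $k$-variety has \emph{property} (A) if it satisfies weak approximation over $K$, up to a reparametrisation of the given arcs at $0$ and $\infty$ (Definition \ref{d.A}).

\begin{Th}[\cf Th. \protect{\ref{t.fib}}]\label{T2}
Let $f:X\to Y$ be a smooth projective morphism of smooth $k$-varieties, with separably rationally connected fibres. Suppose that, on the fibres over $Y(K)$, the algebraic Brauer--Manin obstruction is the only one to the Hasse principle and to weak approximation. If $Y$ has property {\rm (A)}, so does $X$.
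\end{Th}

Since $Y$ need not be proper, nothing is assumed about degenerate fibres. The theorem applies to arbitrary towers of Severi--Brauer varieties, quadrics and torsors under tori. Over number fields, results of this kind rest on Schinzel's hypothesis \cite{cts82} or on the conjecture of Harpaz and Wittenberg \cite{hw}. They are known under strong restrictions on the degenerate fibres, as in \cite{bms,hw,aw}. Our substitute for these conjectures is the following statement.

\begin{Th}[\cf Th. \protect{\ref{t.key}}]\label{T3}
Let $Z$ and $S$ be disjoint finite sets of closed points of $\P^1_k$, with $0,\infty\in Z$, and let $n\ge 1$. There is a morphism $\phi:\P^1_k\to\P^1_k$ which is the identity on $Z$, is \'etale along $Z-\{0,\infty\}$, and is such that all closed points of $\phi^{-1}(S)$ have degree divisible by $n$.
\end{Th}

The idea of splitting a conic bundle by such a change of variable is classical; it is carried out with a double cover in \cite{mestre} and with towers of double covers in \cite{bou}. These cannot prove Theorem \ref{T3}. Indeed, if $Z$ contains $\P^1(k)$, every composition factor of $\phi$ permutes $\P^1(k)$, which a map of degree $2$ never does when $q$ is odd.

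Here is how we proceed, say for $n$ a power of $2$ and $q$ odd. If all points of $S$ have even multiplicative order, a suitable map $t\mapsto t^{2^b}$ has the required fibres over $S$, but it is far from injective on $Z$. We deform it into a power of a quotient $A(\tau)x/B(\tau)x$ of additive polynomials, where $\tau$ is a Frobenius operator. The values of this quotient on $Z$ are those of the rational function $A/B$. Its fibres over $S$, on the other hand, are governed only by certain \emph{norms} of $A/B$. We may therefore multiply $A/B$ by a function of norm $1$ so as to correct the values on $Z$, without disturbing the fibres over $S$. Two preliminary changes of variable put $S$ in the position required by this argument.

Section \ref{s1} collects the tools. Theorem \ref{T3} is proven in Section \ref{s2} and Theorem \ref{T2} in Section \ref{s3}. In Section \ref{s4} we deduce Theorem \ref{T1} and list the questions which remain.

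\subsection*{Conventions} The field $k=\F_q$ has arbitrary characteristic $p$, and $\bar k$ is an algebraic closure of it. Varieties are separated and geometrically integral. We write $K_v$ for the completion of $K=k(t)$ at a place $v$, and $K^s$ for a separable closure of $K$. The \emph{degree} of $x\in\P^1(\bar k)$ is $\deg x=[k(x):k]$; the \emph{order} of $x\in\bar k^*$ is its order in the group $\bar k^*$.

\section{Notation and tools}\label{s1}

\subsection{Stable sets and $Z$-maps}

A \emph{stable set} is a finite Galois-stable subset of $\P^1(\bar k)$. We identify it with a finite set of places of $K$. The letter $Z$ will always denote a stable set containing $0$ and $\infty$, and we put $Z^*=Z-\{0,\infty\}$.

\begin{defn}
A \emph{$Z$-map} is a $k$-morphism $\phi:\P^1\to\P^1$ such that $\phi(z)=z$ for all $z\in Z$, and which is \'etale at every point of $Z^*$.
\end{defn}

A $Z$-map is nonconstant, and a composition of $Z$-maps is a $Z$-map. If $S$ is a stable set disjoint from $Z$, so is $\phi^{-1}(S)$.

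\begin{lemma}\label{l.crt}
a) For any power $Q$ of $q$, there is a $Z$-map $\psi\in k[t]$ such that $\psi(\F_Q)\subseteq Z$ and $\psi'(0)=1$.\\
b) There are $Z$-maps of any sufficiently large degree.
\end{lemma}

\begin{proof}
Let $G=\prod_{z\in Z-\{\infty\}}(t-z)$. For a), use the Chinese remainder theorem to find $\psi\equiv t\pmod{G^2}$ vanishing on $\F_Q-Z$. For b), take $t+t^jG^2$.
\end{proof}

\subsection{Additive polynomials}\label{s.add}

Let $Q$ be a power of $q$, and let $\tau$ be the $\F_Q$-linear map $x\mapsto x^Q$ of $\bar k$. To a polynomial $A=\sum a_i\lambda^i\in k[\lambda]$ and a divisor $m$ of $Q-1$, we attach
\[A(\tau)x=\sum a_ix^{Q^i},\qquad A^{[m]}(t)=\sum a_it^{(Q^i-1)/m}\in k[t].\]
This dictionary goes back to Ore \cite{ore}. The $A^{[Q-1]}$ are Abhyankar's projective polynomials \cite{abh}, and Cohen used the $tA^{[m]}(t)^m$ to construct exceptional polynomials \cite{cohen}.

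\begin{lemma}\label{l.add}
a) We have $A(\tau)x=xA^{[m]}(x^m)$.\\
b) If $y\in\F_Q^*$, then $A^{[m]}(y)=A(y^{(Q-1)/m})$.\\
c) If $x^m\in\F_{Q^d}$, then $x\in\F_{Q^N}$ with $N=(Q-1)d$. This applies with $d=\deg(x^m)$.\\
d) If $A$ is prime to $\lambda^N-1$, then $A(\tau)$ is injective on $\F_{Q^N}$.
\end{lemma}

\begin{proof}
a) is clear, and b) holds because $(Q^i-1)/(Q-1)\equiv i\pmod{Q-1}$. In c), $\tau^d$ multiplies $x$ by an element of $\mu_m\subseteq\F_Q^*$. Finally, d) follows from B\'ezout's identity in $k[\lambda]$.
\end{proof}

\subsection{Polynomials whose roots have large order}

\begin{lemma}\label{l.cheb}
Let $\ell\ne p$ be a prime and $b\ge1$. Let $T\subset\bar k^*$ be a stable set and $u:T\to\bar k^*$ a Galois-equivariant map. There exists $h\in k[\lambda]$ which restricts to $u$ on $T$, and all of whose roots are nonzero, of order divisible by $\ell^b$.
\end{lemma}

\begin{proof}
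We may assume $T\neq\emptyset$. Put $G=\prod_{z\in T}(\lambda-z)$ and $R=k[\lambda]/(G)$, so that $u$ is an element of $R^*$. Let $L/k(\lambda)$ be the Carlitz cyclotomic extension of conductor $G$ \cite[Ch. 12]{rosen}. It is Galois with group $R^*$, has constant field $k$ and is unramified outside $T\cup\{\infty\}$. The Frobenius element of a monic irreducible polynomial prime to $G$ is its class in $R^*$.

Let $k_1=k(\mu_{\ell^b})$ and $M=k_1(\lambda^{1/\ell})$, a Galois extension of $k(\lambda)$. Its inertia group at $0$ is $\Gal(M/k_1(\lambda))$. Hence $L\cap M\subseteq L\cap k_1(\lambda)=k(\lambda)$, and
\[\Gal(LM/k(\lambda))=R^*\times\Gal(M/k(\lambda)).\]
Let $\sigma$ generate $\Gal(M/k_1(\lambda))$. By Chebotarev's theorem \cite[Th. 9.13A]{rosen}, some monic irreducible $h$, prime to $\lambda G$, has the class of $(u,\sigma)$ as its Frobenius class. Then $h\equiv u\pmod G$. If $\beta$ is a root of $h$, the field $k(\beta)$ contains $\mu_{\ell^b}$, and $\beta$ is not an $\ell$-th power in it. So $\ell^b$ divides the order of $\beta$.
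\end{proof}

\section{Changes of variable}\label{s2}

\subsection{Statement and first reductions}\label{s.red}

This section is devoted to the proof of:

\begin{thm}\label{t.key}
Let $S$ be a stable set disjoint from $Z$, and let $n\ge1$. There is a $Z$-map $\phi$ such that $n\mid\deg y$ for all $y\in\phi^{-1}(S)$.
\end{thm}

For any $k$-morphism $\phi:\P^1\to\P^1$, the degree of $\phi(y)$ divides that of $y$. Therefore, in proving the theorem, we are allowed two operations on $S$:
\begin{itemize}
\item to replace it by its inverse image under a $Z$-map;
\item to remove from it the points of degree divisible by $n$.
\end{itemize}

We argue by induction on $n$, the case $n=1$ being trivial. Composing $Z$-maps, we reduce to $n=\ell^a$ with $\ell$ prime and $a\geq 1$.

\subsection{Proof of Theorem \ref{t.key}: the case $\ell=p$}

Choose $Q=q^d$ with $p^a\mid d$ and $Z\subseteq\P^1(\F_Q)$. By Lemma \ref{l.crt} a) and the two operations above, we may assume that $S$ does not meet $\P^1(\F_Q)$ and contains no point of degree divisible by $p^a$. Then $S\subset\F_{Q^r}$ for some $r$ prime to $p$. Put
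\[\phi(t)=\frac1r\bigl(t+t^Q+\dots+t^{Q^{r-1}}\bigr).\]
This is a $Z$-map. Suppose that $\phi(y)\in S$ and $p^a\nmid\deg y$. Then $(\tau^N-1)y=0$ for some $N$ prime to $p$. On the other hand $(\tau^r-1)\phi(y)=0$, whence $(\tau^r-1)^2y=0$. As $\lambda^N-1$ is separable, we get $y\in\F_{Q^r}$. But then $\phi(y)\in\F_Q$, a contradiction. \qed

\subsection{Thinning out $S$}

From now on $\ell\ne p$. We fix a primitive $\ell$-th root of unity $\omega$, and a power $Q_0$ of $q$ such that
\[Z\subseteq\P^1(\F_{Q_0}),\qquad \ell\mid Q_0-1.\]
Let $H\subset\bar k^*$ be the group of elements whose order divides some power of $Q_0-1$. It contains $Z^*$ and $\mu_\ell$. Although infinite, it is sparse. Indeed, for a prime $\pi\mid Q_0-1$ we have $v_\pi(Q_0^{2d}-1)=v_\pi(Q_0^2-1)+v_\pi(d)$, so that
\begin{equation}\label{eq.H}
|H\cap\F_{q^d}|\le(Q_0^2-1)\,d\qquad(d\ge1).
\end{equation}

The next proof is a simple closed point sieve, in the manner of \cite{poonen}.

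\begin{prop}\label{p.thin}
Let $S$ be a stable set disjoint from $Z$. There is a $Z$-map $\psi$ such that $S'=\psi^{-1}(S)$ does not meet $H$, and $\omega s\notin S'$ for all $s\in S'$.
\end{prop}

\begin{proof}
Choose a power $Q$ of $Q_0$ such that $\F_Q$ contains the finitely many $x\in\bar k$ with $|k(x^\ell)|\le\ell|S|$. Let $\psi_0$ be given by Lemma \ref{l.crt} a). We look for $\psi$ in the form
\[\psi(t)=\psi_0(t)+(t^Q-t)^\ell g(t^\ell),\qquad g\in k[t].\]
Any such $\psi$ is a $Z$-map which sends $\F_Q$ into $Z$. The polynomial $\psi(\omega t)-\psi(t)$ does not depend on $g$, and is nonconstant since $\psi_0'(0)=1$. Let $\Lambda\subset\bar k$ be the finite set where its value is a difference of two elements of $S$. If $s$ and $\omega s$ both lie in $S'$, then $s\in\Lambda$. So it suffices to find $g$ such that
\[\psi(x)\notin S\quad\text{for all }x\in(\Lambda\cup H)-\F_Q.\]

Let $\sP$ be the set of minimal polynomials over $k$ of the $x^\ell$, for these $x$. By \eqref{eq.H}, $\sP$ has at most $c_1d$ elements of degree $d$, for some constant $c_1$. Say that $g$ is \emph{bad at} $P\in\sP$ if $\psi$ sends some root of $P(t^\ell)$ into $S$. This only depends on $g$ modulo $P$. Up to conjugacy, the roots of $P(t^\ell)$ are the $\ell$ elements of a coset $\mu_\ell x$, and $x^Q-x\ne0$. Hence at most $\ell|S|$ classes modulo $P$ are bad. By the choice of $Q$, we have $\ell|S|<q^{\deg P}$.

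Choose $d_0$ such that $\sum_{d>d_0}c_1d\,\ell|S|\,q^{-d}<1/2$. Let $G$ be the product of the elements of $\sP$ of degree $\le d_0$, and choose $g_0$ which is bad at none of them. Take $g=g_0+Gg_1$, with $g_1$ uniformly distributed among the polynomials of degree $<M$. If $P\in\sP$ has degree $d>d_0$, the probability that $g$ is bad at $P$ is at most $\ell|S|q^{-\min(d,M)}$.

Moreover, a point sent into $S$ is a root of the nonzero polynomial $\prod_{s\in S}(\psi-s)\in k[t]$, whose degree is at most $c_2M$ with $c_2$ independent of $M\geq 1$. So $g$ is never bad at $P$ when $d>c_2M$. The probability that $g$ is bad somewhere is thus at most
\[1/2+c_1(c_2M)^2\ell|S|q^{-M},\]
which is $<1$ for $M$ large.
\end{proof}

\subsection{Multiplying by roots of unity}

\begin{prop}\label{p.twist}
Let $S\subset\bar k^*-H$ be a stable set such that $\omega\in k(s)$ and $\omega s\notin S$ for all $s\in S$. There is a $Z$-map $\sigma$ with the following property: if $y\in\sigma^{-1}(S)$ and $\ell^a\nmid\deg y$, then $y\notin H$ and $\ell$ divides the order of $y$.
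\end{prop}

\begin{proof}
Choose a power $Q$ of $Q_0$ with $S\subset\F_Q$, and write $Q-1=\ell^jm$ with $\ell\nmid m$. For $y\in\F_Q^*=\mu_{\ell^j}\times\mu_m$, let $y'$ be its component in $\mu_m$.

We define a Galois-equivariant map $\epsilon:\mu_m\to\mu_\ell$. Outside $S$, put $\epsilon=1$. In each Galois orbit of $S\cap\mu_m$, choose a point $s$, put $\epsilon(s)=\omega$ and extend by equivariance, which is possible because $\omega\in k(s)$. Then
\begin{equation}\label{eq.eps}
\epsilon(y)y\notin S\quad\text{for all }y\in\mu_m.
\end{equation}
The map $y\mapsto y^{\ell^j}$ is bijective on $\mu_m$, and $y\mapsto y^m$ is bijective on $\mu_\ell$. So Lemma \ref{l.cheb} gives $h\in k[\lambda]$, with nonzero roots of order divisible by $\ell^{a+j}$, such that $h(y^{\ell^j})^m=\epsilon(y)$ for $y\in\mu_m$. Put $\sigma(t)=t\,h^{[m]}(t)^m$. By Lemma \ref{l.add} a) and b),
\begin{align}
\sigma(x^m)&=(h(\tau)x)^m&&(x\in\bar k),\label{eq.s1}\\
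\sigma(y)&=\epsilon(y')y&&(y\in\F_Q^*).\label{eq.s2}
\end{align}

Clearly $\sigma$ fixes $0$ and $\infty$. If $z\in Z^*$, then $z'\in H$, hence $z'\notin S$ and $\sigma(z)=z$. The map $x\mapsto x^m$ is \'etale away from $0$ and $\infty$, and $h(\tau)$ is \'etale since $h(0)\ne0$. Thus $\sigma$ is \'etale at $z$ by \eqref{eq.s1}, and is a $Z$-map.

Now let $\sigma(y)\in S$, with $\ell^a\nmid\deg y$. By \eqref{eq.s2}, $\sigma$ permutes $\F_Q^*$, so $\sigma(y)=\sigma(y_0)$ for some $y_0\in\F_Q^*$. Write $y=x^m$ and $y_0=x_0^m$. By \eqref{eq.s1}, after multiplying $x_0$ by an element of $\mu_m$, we have $h(\tau)x=h(\tau)x_0$. Both $x$ and $x_0$ lie in $\F_{Q^N}$ for $N=(Q-1)\deg y$, by Lemma \ref{l.add} c). As $\ell^{a+j}\nmid N$, the polynomial $h$ is prime to $\lambda^N-1$, and Lemma \ref{l.add} d) gives $x=x_0$. Therefore $y\in\F_Q^*$ and $\epsilon(y')y\in S$. This shows that $y\notin H$ and, by \eqref{eq.eps}, that $y\notin\mu_m$.
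\end{proof}

\subsection{Deforming a power map}

We come to the main step.

\begin{prop}\label{p.main}
Let $S\subset\bar k^*-H$ be a stable set, all of whose elements have order divisible by $\ell$. There is a $Z$-map $\rho$ such that $\ell^a\mid\deg y$ for all $y\in\rho^{-1}(S)$.
\end{prop}

\begin{proof}
We may assume $S\ne\emptyset$. Choose a power $Q$ of $Q_0$ with $S\subset\F_Q$, and let $m$ be the largest divisor of $Q-1$ which is prime to $Q_0-1$. It is odd and prime to $p$. Since $S\cap H=\emptyset$, we have
\begin{equation}\label{eq.zeta}
s^{(Q-1)/m}\ne1\quad\text{for all }s\in S;
\end{equation}
in particular $m>1$. Put $b=a+v_\ell(Q-1)$ and $e=\ell^b$, and choose $m'$ with $mm'\equiv1\pmod{Q_0-1}$. We proceed in three steps.

A) \emph{A function of norm $1$.} In the group ring $\Z[\mu_m]$, write
\[\prod_{\substack{\pi\mid m\\ \pi\text{ prime}}}\Bigl(\sum_{\eta\in\mu_\pi}[\eta]-\pi[1]\Bigr)=\sum_{\eta\in\mu_m}c(\eta)[\eta].\]
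The function $c$ is Galois-invariant. It takes the value $1$ at any element $\eta_0$ whose order is the product of the primes dividing $m$; we fix such an $\eta_0$. The factor of index $\pi$ is killed by $\sum_{\eta\in\mu_\pi}[\eta]$. Hence the sum of $c$ over any coset of any nontrivial subgroup of $\mu_m$ is zero.

Let $T=\mu_mZ^*$. Since $m$ is prime to $Q_0-1$, an element $\eta z$ of $T$ determines $\eta$ and $z$, and $k(\eta z)=k(\eta,z)$. For one point $z$ in each Galois orbit of $Z^*$, choose $u(\eta_0z)\in k(\eta_0,z)^*$ whose norm to $k(z)$ is $z^{m'-e}$. Extend $u$ equivariantly to the orbits of these points $\eta_0z$, and by $1$ to the rest of $T$. Let $h$ be given by Lemma \ref{l.cheb} for $T$, $u$ and $b$, and define
\[A=\lambda^e\prod_{c(\eta)>0}h(\eta\lambda)^{c(\eta)},\qquad B=\prod_{c(\eta)<0}h(\eta\lambda)^{-c(\eta)}.\]
These polynomials belong to $k[\lambda]$ and do not vanish on $Z^*$. We have $A(0)=0$, $B(0)\ne0$ and $\deg A=\deg B+e$. If $\zeta\in\mu_m$ has order $r>1$, the property of $c$ and the oddness of $r$ give
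\begin{equation}\label{eq.norm}
\prod_{i=0}^{r-1}A(\zeta^i\lambda)=\lambda^{er}\prod_{i=0}^{r-1}B(\zeta^i\lambda).
\end{equation}
If $z$ is one of the chosen points, then $h(\eta z)=1$ unless $\eta$ is conjugate to $\eta_0$ over $k(z)$. So $\prod_\eta h(\eta z)^{c(\eta)}$ is the norm of $u(\eta_0z)$. By equivariance,
\begin{equation}\label{eq.val}
A(z)/B(z)=z^{m'}\quad\text{for all }z\in Z^*.
\end{equation}

B) \emph{The map $\rho$.} Write $\tilde A=A^{[Q-1]}$ and $\tilde B=B^{[Q-1]}$, and put
\[\rho=(\tilde A/\tilde B)^m.\]
It fixes $0$ because $A(0)=0\ne B(0)$, and $\infty$ because $\deg A>\deg B$. It fixes the points of $Z^*$ by \eqref{eq.val} and Lemma \ref{l.add} b). The nonzero exponents in $\tilde A$ and $\tilde B$ are congruent to $1$ modulo $p$. Thus $t\tilde A'=\tilde A$ and $t\tilde B'=\tilde B-B(0)$, whence
\[t\rho'/\rho=mB(0)/\tilde B.\]
So $\rho$ is \'etale along $Z^*$, and is a $Z$-map.

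C) \emph{The fibres over $S$.} Suppose that $\rho(y)=s\in S$ and $\ell^a\nmid\deg y$. Put $N=(Q-1)\deg y$, so that $\ell^b\nmid N$. Let $\xi\in k(y)$ be the value of $\tilde A/\tilde B$ at $y$. Then $\xi^m=s$, and
\[\zeta=\xi^{Q-1}=s^{(Q-1)/m}\]
is an element of $\mu_m$, of order $r>1$ by \eqref{eq.zeta}. Note that $\xi^r\in\F_Q$. We have $\tilde A(y)=\xi\tilde B(y)$; if $\tilde B(y)=0$, this is because $\xi$ is finite. Choose $x$ with $x^{Q-1}=y$. By Lemma \ref{l.add} a) and c), $x$ is a nonzero element of $\F_{Q^N}$ and
\[A(\tau)x=\xi B(\tau)x.\]

Regard $\tau$ and multiplication by $\xi$ as $\F_Q$-linear operators on $\F_{Q^N}$, and extend them linearly to the $\bar k$-vector space $W=\F_{Q^N}\otimes_{\F_Q}\bar k$. They satisfy
\[\tau\xi=\zeta\xi\tau,\qquad\tau^N=1,\]
and $\xi^r$ is a scalar. The operator $A(\tau)-\xi B(\tau)$ commutes with $\tau^r$ and has a nonzero kernel. This kernel therefore contains an eigenvector $w$ of $\tau^r$, say with eigenvalue $\beta^r\ne0$. As $r$ is prime to $p$, we may write
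\[w=\sum_{i\in\Z/r}w_i,\qquad\tau w_i=\zeta^i\beta w_i.\]
Changing $\beta$ by a power of $\zeta$, we may assume $w_0\ne0$; then $\beta^N=1$. Since $\xi w_i$ lies in the eigenspace of $\tau$ for $\zeta^{i+1}\beta$, the equation $A(\tau)w=\xi B(\tau)w$ reads
\[A(\zeta^{i+1}\beta)\,w_{i+1}=B(\zeta^i\beta)\,\xi w_i\qquad(i\in\Z/r).\]
Going once around the cycle, we obtain
\[\prod_iA(\zeta^i\beta)=\xi^r\prod_iB(\zeta^i\beta).\]

All the $\eta\zeta^i\beta$, for $\eta\in\mu_m$, are $N$-th roots of unity, while the roots of $h$ have order divisible by $\ell^b$. So no $B(\zeta^i\beta)$ vanishes, and \eqref{eq.norm} yields $\beta^{er}=\xi^r$. Raising this to the power $m/r$, we get $s=\beta^{em}$. But $\beta^e$ has order prime to $\ell$, since $e=\ell^b\nmid N$. This contradicts the hypothesis on $S$.
\end{proof}

\subsection{Proof of Theorem \ref{t.key}: the case $\ell\ne p$}

By induction the theorem holds for the integer $\ell-1$, so we may assume that $\omega\in k(s)$ for all $s\in S$. This condition passes to inverse images. By Proposition \ref{p.thin}, we may then assume that $S$ satisfies the hypotheses of Proposition \ref{p.twist}. Replace $S$ by $\sigma^{-1}(S)$ and remove the points of degree divisible by $\ell^a$. The remaining set satisfies the hypotheses of Proposition \ref{p.main}, which completes the proof. \qed

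\section{The fibration theorem}\label{s3}

A $Z$-map may be ramified at $0$ and $\infty$. In order to iterate fibrations, we therefore need neighbourhoods of local points which make sense over all finite extensions at once.

\subsection{Balls}

Let $X$ be a smooth $k$-variety, $F$ a local field containing $k$ and $x\in X(F)$. Choose an affine open subset $U\subseteq X$ with $x\in U(F)$, generators $g_1,\dots,g_r$ of the $k$-algebra $\sO(U)$, and $\epsilon>0$. For a finite extension $F'/F$, with the absolute value extending that of $F$, put
\[\sN(F')=\{y\in U(F')\mid |g_i(y)-g_i(x)|<\epsilon\text{ for all }i\}.\]
This is an open subset of $X(F')$. We call $\sN$ a \emph{ball} around $x$. Inclusions between balls are understood to hold for all $F'$.

\begin{lemma}\label{l.balls}
Let $\sN$ be a ball around $x$.\\
a) If $X'\subseteq X$ is a dense open subset, $\sN$ contains a ball of $X'$ around some point of $X'(F)$.\\
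b) If $f:X\to Y$ is a smooth morphism of smooth varieties, there is a ball $\sN'$ around $f(x)$ such that $\sN'(F')\subseteq f(\sN(F'))$ for all $F'$.
\end{lemma}

\begin{proof}
By the implicit function theorem, \'etale coordinates at an $F$-point identify a neighbourhood of it with a polydisc. The identification is given by power series over $F$, which converge on the polydisc of the same radius over every $F'$. Hence balls and polydiscs around the point are cofinal in each other. The $F$-points of a polydisc are Zariski dense, and each of them is a centre of it, which gives a). For b), choose coordinates in which $f$ is a projection.
\end{proof}

\subsection{Property (A)}

A $Z$-map $\phi$ defines a $k$-endomorphism $\phi^*$ of $K$, which extends continuously to $K_v$ for $v\in Z$. Let $K_v^\phi$ denote the field $K_v$, viewed as a finite extension of itself through $\phi^*$. As $X$ is defined over $k$, the set $X(K_v^\phi)$ is just $X(K_v)$, and it contains $X(K)$. If $\psi$ is another $Z$-map and $\sN$ is a ball over $K_v$, then $\psi^*$ sends $\sN(K_v^\phi)$ into $\sN(K_v^{\phi\circ\psi})$.

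\begin{defn}\label{d.A}
A smooth $k$-variety $X$ has \emph{property} (A) if the following holds. For any $Z$ and any balls $\sN_v$ around points of $X(K_v)$, $v\in Z$, there exist a $Z$-map $\phi$ and a point $x\in X(K)$ such that $x\in\sN_v(K_v^\phi)$ for all $v\in Z$.
\end{defn}

By Lemma \ref{l.balls} a), this only depends on the function field of $X$. It holds for $\P^n$, with $\phi$ the identity.

\begin{prop}\label{p.A}
Suppose that $X$ has property {\rm (A)}.\\
a) $X(K)$ is dense in $\prod_{v\ne0,\infty}X(K_v)$.\\
b) Suppose moreover that $X$ is proper and $X(k)\ne\emptyset$. If $D\subset\P^1$ is a finite subscheme which is reduced at $0$ and $\infty$, every morphism $D\to X$ extends to $\P^1$.
\end{prop}

\begin{proof}
Let $Z$, $\sN_v$, $\phi$ and $x$ be as in Definition \ref{d.A}, and view $x$ as a rational map from $\P^1$ to $X$. For $v\in Z^*$, the map $\phi^*$ is an isometric automorphism of $K_v$. Put $t_v=(\phi^*)^{-1}(t)$. Then $x$ is defined at $t_v$, and $x(t_v)=(\phi^*)^{-1}(x)$ belongs to $\sN_v(K_v)$. Choose $\chi\in K$ which fixes $0$ and $\infty$ and is close to $t_v$ for all $v\in Z^*$. By continuity,
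\begin{equation}\label{eq.chi}
x\circ\chi\in\sN_v(K_v)\quad\text{for all }v\in Z^*.
\end{equation}

If the product in a) is not empty, then $X$ has points over $K_1\simeq k((t))$, hence over $K_0$ and $K_\infty$. So we may complete any finite family of balls by balls at $0$ and $\infty$, and \eqref{eq.chi} gives a).

In b), we may assume that the support $Z$ of $D$ contains $0$ and $\infty$. As $X$ is smooth, the given morphism lifts to an integral point of $X(K_v)$ for each $v\in Z$. Take small balls around these points, defined by affine neighbourhoods of their reductions. The point $x\circ\chi$ defines a morphism $\P^1\to X$, which has the required restriction along $Z^*$ by \eqref{eq.chi}. At $0$ and $\infty$ it has the same values as $x$. These are the required ones, since $\phi^*$ induces the identity on the residue fields.
\end{proof}

\subsection{Going up a fibration}

For a smooth proper $K$-variety $V$, write $V^s=V\otimes_KK^s$ and $\Br_1V=\ker(\Br V\to\Br V^s)$. Let $V(\A_K)^{\Br_1}$ be the set of adelic points orthogonal to $\Br_1V$ for the Brauer--Manin pairing \cite[\S 13.3]{ctsk}.

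\begin{thm}\label{t.fib}
Let $f:X\to Y$ be a smooth proper morphism of smooth $k$-varieties. Suppose that for each $y\in Y(K)$, the fibre $V=X_y$ is a $K$-variety such that
\begin{enumerate}
\item[(i)] $\Pic V^s$ is free of finite rank;
\item[(ii)] $V(\bar k(t))\ne\emptyset$;
\item[(iii)] $V(K)$ is dense in $V(\A_K)^{\Br_1}$.
\end{enumerate}
If $Y$ has property {\rm (A)}, so does $X$.
\end{thm}

Conditions (i) and (ii) hold when $V$ is projective and separably rationally connected, the second by the theorem of de Jong and Starr \cite{djs}. So this contains Theorem \ref{T2}.

\begin{proof}
Let balls $\sN_v$, $v\in Z$, be given on $X$. We make three successive changes of variable, using the fact that $X_{\phi^*y}$ is the base change of $X_y$ along $\phi^*:K\to K$.

A) \emph{Local points above $Z$.} Choose balls $\sN'_v$ on $Y$ as in Lemma \ref{l.balls} b). Property (A) for $Y$ gives a $Z$-map $\phi_1$ and a point $y_1\in Y(K)$ such that, for $v\in Z$, the fibre $V_1=X_{y_1}$ has a $K_v$-point lying in $\sN_v(K_v^{\phi_1})$.

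B) \emph{Local points everywhere.} Let $S$ be the set of places $v$ such that $V_1(K_v)=\emptyset$. It is finite by the Lang--Weil estimates and Hensel's lemma, and it does not meet $Z$. By (ii), $V_1$ has a point over $\F_{q^n}(t)$ for some $n$. Let $\phi_2$ be given by Theorem \ref{t.key}, and put $y_2=\phi_2^*y_1$ and $V=X_{y_2}$.

We claim that $V(K_w)\ne\emptyset$ for every place $w$. This is clear if $\phi_2(w)\notin S$; otherwise it holds because $K_w$ contains $\F_{q^n}$. So $V$ has an adelic point $(x_v)$ such that $x_v\in\sN_v(K_v^{\phi_1\circ\phi_2})$ for $v\in Z$.

C) \emph{The Brauer--Manin condition.} Let $L/K$ be a finite Galois extension splitting $\Pic V^s$, with group $\Gamma$. By Chebotarev's theorem, there is a stable set $Z'\supseteq Z\cup\{1\}$ such that every conjugacy class of $\Gamma$ is the Frobenius class of a place of $Z'$ unramified in $L$. By Lemma \ref{l.crt} b), choose a $Z'$-map $\phi_3$ of degree $d$ divisible by $|\Gamma|$. It defines a separable extension $K'/K$ of degree $d$, with $K'=k(t)$.

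Above each place of $Z'$, there is a place of $K'$ with the same residue field. So the image of $\Gal(K^s/K')$ in $\Gamma$ meets every conjugacy class, hence equals $\Gamma$. By (i), it follows that
\[H^1(K,\Pic V^s)=H^1(\Gamma,\Pic V^s)=H^1(K',\Pic V^s).\]
Since $H^3(K,\mathbf{G}_m)=0$ for a global field, the Hochschild--Serre spectral sequence identifies the first group with $\Br_1V/\Br K$, and similarly over $K'$. Hence $\Br_1V_{K'}$ is generated by $\Br K'$ and $\Br_1V$, and $d\alpha$ comes from $\Br K$ for all $\alpha\in\Br_1V$.

Let $(x_w)$ be the image of $(x_v)$ in $V(\A_{K'})$. For $\alpha\in\Br_1V$, the reciprocity law gives
\[\sum_w\inv_w\alpha(x_w)=d\sum_v\inv_v\alpha(x_v)=0.\]
So $(x_w)$ is orthogonal to $\Br_1V_{K'}$. Now $V_{K'}$ is the fibre of $f$ at $\phi_3^*y_2$, and the component of $(x_w)$ at $v\in Z$ belongs to the open set $\sN_v(K_v^\phi)$, where $\phi=\phi_1\circ\phi_2\circ\phi_3$. By (iii), this fibre has a rational point in all these open sets.
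\end{proof}

\section{Applications and questions}\label{s4}

\subsection{Towers of fibrations}

\begin{cor}\label{c.towers}
Let $X$ be a smooth $k$-variety. Suppose that there are fields
\[k=F_0\subseteq F_1\subseteq\dots\subseteq F_r=k(X)\]
such that each $F_i$ is the function field over $F_{i-1}$ of a Severi--Brauer variety, of a smooth quadric of positive dimension, or of a torsor under a torus. Then $X$ has property {\rm (A)}, so that Proposition \ref{p.A} applies to it. In particular, Theorem \ref{T1} a) and b) hold.
\end{cor}

\begin{proof}
A torsor under a torus has a smooth projective equivariant compactification \cite{cths}. So each step spreads out to a smooth proper morphism of smooth $k$-varieties, whose fibres are Severi--Brauer varieties, quadrics or such compactifications. We check the hypotheses of Theorem \ref{t.fib}.

Condition (i) is clear, and (ii) holds because $\bar k(t)$ is a $C_1$ field. Severi--Brauer varieties and smooth quadrics over a global field satisfy the Hasse principle, and are rational when they have a point, which gives (iii). For torsors under tori, (iii) is the function field version of the theorem of Voskresenski\u\i\ and Sansuc: see \cite{dh}, and \cite[Prop. 9.5]{cts87} for the Brauer group of the compactification.

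For Theorem \ref{T1} b), it remains to see that $X(k)\ne\emptyset$. The fibre of $X$ at a general point of $\P^n(k((t)))$ is a smooth conic. It has a point over a ramified quadratic extension of $k((t))$, and this point reduces to a $k$-point of $X$.
\end{proof}

\begin{ex}
Let $E$ be a finite separable extension of $F=k(u_1,\dots,u_n)$ and let $P\in F^*$. Corollary \ref{c.towers} applies to any smooth model of the norm equation $N_{E/F}(x)=P(u_1,\dots,u_n)$, whatever $E$ and the factorisation of $P$.
\end{ex}

\subsection{Curves of arbitrary genus}

A curve may have more points of a given degree than $\P^1$, so the next result is not a formal consequence of Theorem \ref{T1} b).

\begin{thm}\label{t.curves}
Let $X$ be a smooth projective surface over $k$. Let $f:X\to\P^1$ be a morphism whose geometric fibres are smooth conics or pairs of lines meeting transversally, the generic one being smooth. If $D$ is a finite reduced subscheme of a smooth projective curve $C$, every morphism $D\to X$ extends to $C$.
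\end{thm}

\begin{proof}
Let $Z=\P^1(\F_Q)$, where $\F_Q$ contains the residue fields of $D$. Let $\alpha\in\Br K$ be the class of the generic fibre of $f$. By weak approximation in $K$, choose $\psi:\P^1\to\P^1$ which fixes each point of $Z$, with ramification index $2$. Then $\psi^*\alpha$ has trivial local invariants along $Z$. Let $S$ be the set of places where its invariant is nontrivial. Apply Theorem \ref{t.key}, with $n$ twice the product of the degrees of these places, and let $\phi$ be the composition of $\psi$ with the resulting map. All local invariants of $\phi^*\alpha$ vanish, so $\phi^*\alpha=0$. Therefore
\[X'=X\times_{\P^1,\phi}\P^1\]
has a section over $\P^1$, and is a $k$-rational surface.

Let $v\in D$ have residue field $\kappa$, let $x\in X(\kappa)$ be its image and let $z=f(x)$. Since $\phi(z)=z$, we get a point $(x,z)\in X'(\kappa)$. Let $s$ be a local parameter of $\P^1_\kappa$ at $z$. We claim that $X'\to\P^1$ has a section over $\Spec\kappa[[s]]$ passing through $(x,z)$. There are three cases.
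\begin{itemize}
\item If $f$ is smooth at $x$, this is Hensel's lemma.
\item If the fibre consists of two lines conjugate over $\kappa$, then $x$ is its only $\kappa$-point, and any global section will do.
\item Otherwise $x$ is the intersection of two lines defined over $\kappa$. Then $X'$ has a formal equation $u_1u_2=g(s)$ at $(x,z)$, with $g\in s^2\kappa[[s]]$ because $\phi$ is ramified at $z$. Take $u_1=s$ and $u_2=g(s)/s$.
\end{itemize}

Identifying $\kappa[[s]]$ with the completed local ring of $C$ at $v$, we obtain for each $v\in D$ a local point of the smooth locus of $X'$. This locus is $k$-rational, so it satisfies weak approximation over $k(C)$. A $k(C)$-point close to these local points gives a morphism $C\to X'\to X$ with the required values on $D$.
\end{proof}

\begin{rk}
The dominant map $X'\to X$ shows in passing that $X$ is $k$-unirational, and the case $D=\{0,\infty\}$ of Theorem \ref{T1} b) shows that $R$-equivalence is trivial on $X(k)$; compare the questions in \cite[\S 1]{bou}. These consequences only use $Z=\{0,\infty\}$, for which a power map can replace Proposition \ref{p.main}.
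\end{rk}

\subsection{Questions}

The following points are left open by our method.

\begin{enumerate}
\item In Theorem \ref{t.key}, can $\phi$ be chosen \'etale at $0$ and $\infty$ as well? This would give weak approximation at all places of $K$ in Corollary \ref{c.towers}. Our maps $\sigma$ and $\rho$ are both ramified at $\infty$, and $\rho$ is also ramified at $0$.
\item Does Theorem \ref{t.curves} hold for conic bundles over $\P^n$ with $n\ge2$?
\item Is there an analogue of Theorem \ref{t.fib} for fibrations over $K$ which are not defined over $k$?
\end{enumerate}

\end{document}
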